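\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\Tr{\mathop{\rm Tr}\nolimits}
\def\ep{\epsilon}
\def\up{\uparrow}
\def\dn{\downarrow}
\def\proof{\medskip\noindent{\bf Proof. }}
\def\qed{\hfill$\square$\bigskip}

\begin{document}

\title{Divergence and large order behavior of perturbation theory for the continuum Fermi gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the formal series $\sum p_ng^n$ for the pressure of a two-component Fermi gas in $\R^d$ at positive temperature, in the thermodynamic limit and without ultraviolet cutoff. For bounded, exponentially decaying pair potentials and $d\ge2$ we prove that
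$$
|p_n|^{1/n}=O\big((n/\log n)^{(d-2)/(d+1)}\big).
$$
When $d\ge3$ and the interaction is a positive definite potential between the two components, this order is attained for all chemical potentials outside a set of capacity zero. The series then diverges, as Dyson's collapse argument predicts. The result extends to almost every potential. For $d=3$ the exponent is $1/4$, while in a fixed volume it is $1/5$.
\end{abstract}

\section{Introduction}

Let $\T_L=(\R/L\Z)^d$, with $L$ a positive integer, and write $\xi=(x,\sigma)$ for a position together with a spin $\sigma\in\{\up,\dn\}$. On the fermionic Fock space over $L^2(\T_L\times\{\up,\dn\})$, let $N$ be the number operator and set
$$
T=-\sum_i\Delta_{x_i},\qquad V=\sum_{i<j}v_L(\xi_i,\xi_j).
$$
Here $v_L$ is the periodization of a real symmetric pair potential $v(\xi,\xi')=v_{\sigma\sigma'}(x-x')$. We assume throughout that for some $C,c>0$
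\begin{equation}\label{decay}
|v_{\sigma\sigma'}(x)|\le Ce^{-c|x|},\qquad x\in\R^d.
\end{equation}

Fix an inverse temperature $\beta>0$ and a fugacity $z=e^{\beta\mu}$. When $\Tr z^Ne^{-\beta(T-gV)}$ is expanded in powers of $g$, the $n$-th coefficient is
\begin{equation}\label{Zn}
Z_{L,n}=\int_{0<\tau_1<\cdots<\tau_n<\beta}
\Tr\big(z^Ne^{-(\beta-\tau_n)T}Ve^{-(\tau_n-\tau_{n-1})T}\cdots Ve^{-\tau_1T}\big)\,d\tau .
\end{equation}
This is finite because $|V|\le CN^2$. Define $p_{L,n}=p_{L,n}(z)$ by the formal identity
\begin{equation}\label{pLn}
\sum_{n\ge0}Z_{L,n}g^n=\exp\Big\{\beta L^d\sum_{n\ge0}p_{L,n}g^n\Big\}.
\end{equation}
The limit $p_n=\lim_{L\to\infty}p_{L,n}$ exists, and for $n\ge1$ it is the sum of the connected vacuum Feynman diagrams of order $n$. Our subject is the resulting series for the pressure,
\begin{equation}\label{series}
\sum_{n\ge0}p_n(z)g^n.
\end{equation}

The question whether (\ref{series}) converges has two sources. The older one is Dyson's argument \cite{Dy}, that a series in a coupling constant should diverge if the system is unstable for one sign of the coupling. For $d\ge3$ an arbitrarily weak attraction makes the Fermi gas collapse, and so (\ref{series}) is expected to diverge; see \cite{VKPS}, and Baker's review \cite{Ba} for the ground state energy. The argument is not a proof, since a convergent series could describe a metastable state.

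For bosonic fields, divergence was proved by Jaffe \cite{Ja}, and growth rates were obtained in \cite{Sp,MR1}. In those models the unrenormalized diagrams of a given order have a common sign. Fermionic diagrams cancel, so much so that the series converges on a lattice or with an ultraviolet cutoff \cite{FMRT,MR2,PS}. We know of no earlier proof that (\ref{series}) diverges for any potential satisfying (\ref{decay}).

The other source is diagrammatic Monte Carlo, in which such coefficients are computed numerically and then resummed by a method adapted to their growth. Using Parisi's Thomas--Fermi approximation \cite{Pa}, Rossi, Ohgoe, Van Houcke and Werner \cite{ROVW} argued that the ladder expansion of the zero-range gas in $\R^3$ has coefficients of size
\begin{equation}\label{fifth}
\Gamma(n/5)\,A^{-n}e^{o(n)}.
\end{equation}
Their calculation is a formal saddle point analysis, with a saddle that is constant in imaginary time. They suggest that the approach may apply to other continuum Fermi systems.

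Our first theorem is an upper bound. Put
\begin{equation}\label{an}
\theta={(d-2)_+\over d+1},\qquad a_n=\Big({n\over\log n}\Big)^\theta\quad(n\ge3),\qquad a_0=a_1=a_2=1 .
\end{equation}
The functions $p_n(z)$ extend holomorphically to $\Omega=\C\setminus(-\infty,-1]$.

\begin{theorem}\label{th-upper}
Let $d\ge1$. For each compact ${\cal K}\subset\Omega$ there is a $C<\infty$ such that
\begin{equation}\label{upper}
|p_n(z)|\le(Ca_n)^n,\qquad n\ge1,\ z\in{\cal K}.
\end{equation}
\end{theorem}

Thus (\ref{series}) has a positive radius of convergence when $d\le2$. Our second theorem shows that (\ref{upper}) is sharp in higher dimensions, including the logarithm. It concerns the gas in which only opposite spins interact:
\begin{equation}\label{model}
v_{\up\up}=v_{\dn\dn}=0,\qquad v_{\up\dn}=v_{\dn\up}=u,
\end{equation}
where $u\not\equiv0$ is real, continuous and positive definite. Examples are $u(x)=e^{-|x|^2}$ and $u(x)=e^{-|x|}$. The sign of $g$ plays no role, so both attraction and repulsion are covered.

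\begin{theorem}\label{th-lower}
Let $d\ge3$, $\beta>0$, and assume (\ref{model}). There is a set $E\subset\R$ of logarithmic capacity zero such that
\begin{equation}\label{main}
0<\limsup_{n\to\infty}\Big({\log n\over n}\Big)^{d-2\over d+1}\big|p_n(e^{\beta\mu})\big|^{1/n}<\infty
\end{equation}
for every $\mu\notin E$. In particular, (\ref{series}) has radius of convergence zero for these $\mu$.
\end{theorem}

A set of capacity zero has Lebesgue measure zero, and even Hausdorff dimension zero. The conclusion carries over to almost every potential, in the following sense.

\begin{corollary}\label{cor}
Let $v$ and $E$ be as in Theorem \ref{th-lower}, and let $\mu\notin E$. If $v'$ is any potential satisfying (\ref{decay}), then (\ref{main}) holds for the potential $v'+\lambda v$ for almost every $\lambda\in\R$.
\end{corollary}

We have not shown that $E$ is empty. Nor does the corollary decide the question for a prescribed potential outside the class (\ref{model}), such as a spin-independent one.

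For $d=3$ the exponent in (\ref{main}) is $1/4$. The exponent $1/5$ of (\ref{fifth}) appears if the volume is held fixed.

\begin{theorem}\label{th-torus}
Let $d\ge3$, and assume (\ref{model}) with $\int u>0$. For every $L$, $\beta$ and $\mu$,
\begin{equation}\label{torus}
0<\limsup_{n\to\infty}n^{-{d-2\over d+2}}\big|p_{L,n}(e^{\beta\mu})\big|^{1/n}<\infty .
\end{equation}
\end{theorem}

The limits of large order and large volume therefore do not commute. Here is a heuristic explanation. A group of $M$ particles in a unit cube binds when $g\approx M^{-(1-2/d)}$. Keeping the group together for all imaginary times costs an action $M^{1+2/d}$. In infinite volume it can instead be assembled briefly and then dispersed, at a cost $M^{1+1/d}\log M$. Setting these costs equal to $n$ gives (\ref{torus}) and (\ref{main}) respectively. The ladder expansion in \cite{ROVW} is a different series from ours, and we make no claim about it.

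\medskip
Outline: Section \ref{sec-local} bounds the contribution of a prescribed distribution of interaction vertices. In Section \ref{sec-upper} this is combined with a cluster expansion to give Theorem \ref{th-upper}. In Section \ref{sec-lower} we prove a lower bound at very small fugacity and deduce Theorem \ref{th-lower}. Corollary \ref{cor} and Theorem \ref{th-torus} are proved in Section \ref{sec-further}. An Appendix contains the elementary facts about Feynman diagrams that we use.

\medskip
Conventions: The letter $Q$ denotes a unit cube with vertices in $\Z^d$. Its center is $x_Q$, the number of particles in it is $N_Q$, and $|Q-Q'|=|x_Q-x_{Q'}|$. We write $[g^n]F$ for a coefficient of a power series, and put
$$
\gamma=(1-2/d)_+,\qquad\hbox{so that}\qquad\theta=\gamma d/(d+1).
$$
The constants $C,c>0$ may change from line to line. They depend only on $d$, $\beta$, $v$ and the compact set ${\cal K}$ containing $z$.

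\section{Local estimates}\label{sec-local}

We need two standard facts. The first is local exclusion, as in Dyson and Lenard \cite{DL}. Let the particles move in $O$, which is either a torus or a bounded union of open lattice boxes with Dirichlet conditions. Imposing Neumann conditions on every unit cube and filling the lowest levels gives
\begin{equation}\label{pauli}
T\ge c\sum_QN_Q^{1+2/d}-C|O|.
\end{equation}

For the second, let ${\cal U}$ be the solution operator over $[0,\beta]$ of $\psi'=-A(\tau)\psi$, interrupted at finitely many times by bounded operators $b_l$. Suppose that ${\rm Re}\,A(\tau)\ge H-e(\tau)$, where $e(\tau)$ is a scalar and $H$ is self-adjoint with $\Tr e^{-\beta H}<\infty$. Put $B=e^{\int e(\tau)d\tau}\prod_l\|b_l\|$. Differentiating the norm of a solution in the $j$-th exterior power shows that $\|\wedge^j{\cal U}\|\le\|\wedge^j(Be^{-\beta H})\|$ for every $j$. By Weyl's majorization inequalities \cite[Chapter 1]{Si},
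\begin{equation}\label{weyl}
|\Tr{\cal U}|\le B\Tr e^{-\beta H},\qquad
|\det(1+z{\cal U})|\le\det(1+|z|Be^{-\beta H}).
\end{equation}

A {\it profile} is a nonzero family $\nu=(\nu_Q)$ of nonnegative integers with finite support $X$. We write $|\nu|=\sum\nu_Q$. For $Q\in X$ let
$$
\ell_Q=(d+1)\lceil\nu_Q^{1/d}\rceil+4 .
$$
For $0\le a\le4$, let $O^{(a)}$ be the union over $Q\in X$ of the open cubes with center $x_Q$ and side $2(\ell_Q-a)+1$. Set $O=O(\nu)=O^{(0)}$. Then $|O|\le C|\nu|$.

For the rest of this section we work in the Fock space over $L^2(O\times\{\up,\dn\})$, with Dirichlet conditions. Let $\tilde v$ be a symmetric complex kernel with $|\tilde v(\xi,\xi')|\le Ce^{-c|x-x'|}$. Given variables $t=(t_Q)_{Q\in X}$, let $t(x)=t_Q$ on $Q\in X$ and $t(x)=0$ elsewhere, and set
$$
V_t=\sum_{i<j}t(x_i)t(x_j)\tilde v(\xi_i,\xi_j).
$$
A {\it source} is a creation or annihilation operator $a^*(f)$ or $a(f)$, where $\|f\|_2\le1$ and $f=0$ on $O^{(4)}$. Sources have norm at most one. For sources $b_1,\dots,b_k$ and times $0<\tau_1<\cdots<\tau_k<\beta$, let
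$$
R(t)=\Tr\big(z^Ne^{-(\beta-\tau_k)(T-V_t)}b_k\cdots b_1e^{-\tau_1(T-V_t)}\big),
$$
regarded as a formal power series in $t$, as in (\ref{Zn}).

\begin{lemma}\label{lem-trace}
If $|\nu|=2n$, then $\big|[t^\nu]R\big|\le C^k(Ca_n)^n$.
\end{lemma}

\proof
We first sort the terms by the largest occupation number seen in each cube. For $M=(M_Q)\in\{1,2,4,\dots\}^X$ and $y\in[0,1]^X$, define $V_{t,y}$ by replacing $t_Q$ in $V_t$ with
$$
t_Q\big(1_{\{N_Q\le M_Q/2\}}+y_QP_Q\big),\qquad P_Q=1_{\{M_Q/2<N_Q\le M_Q\}}.
$$
This is a bounded multiplication operator, so the corresponding trace $R_M(t,y)$ is entire in $t$. The values $y_Q=1$ and $y_Q=0$ cut off $N_Q$ at $M_Q$ and at $M_Q/2$. With the cutoff $1/2$ the variable $t_Q$ disappears. Telescoping therefore gives
\begin{equation}\label{tele}
[t^\nu]R=\sum_M\,[t^\nu]\int_{[0,1]^X}\Big(\prod_{Q\in X}\partial_{y_Q}\Big)R_M(t,y)\,dy .
\end{equation}
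The sum converges, because it is finite at each particle number and $|V_{t,y}|\le CN^2$ for $|t_Q|\le1$.

Fix $M$. We apply Cauchy's inequality on the circles $|t_Q|=\ep M_Q^{-\gamma/2}$, with $\ep\in(0,1)$ to be chosen. On these circles
\begin{equation}\label{Vsmall}
|V_{t,y}|\le C\sum_{Q\in X}|t_Q|^2N_Q^2\,1_{\{N_Q\le M_Q\}}\le C\ep^2\sum_QN_Q^{1+2/d}.
\end{equation}

Each term of $V_{t,y}$ involves at most two of the $y_Q$. By Duhamel's formula, the derivative in (\ref{tele}) is thus a sum over partitions of $X$ into blocks $S$ of size one or two. For each block, the operator $\partial_SV=(\prod_{Q\in S}\partial_{y_Q})V_{t,y}$ is inserted at a time which is integrated over $[0,\beta]$. This operator contains the factor $P_Q$ for each $Q\in S$. Summing over partitions,
\begin{equation}\label{blocks}
\sum\prod_S\beta\|\partial_SV\|
\le\prod_{Q\in X}\Big(1+CM_Q\sum_{Q'\in X}e^{-c|Q-Q'|}M_{Q'}\Big)
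\le e^{C\sum M_Q}.
\end{equation}
Fix a partition and its times, and let $\tau_Q$ be the time of the block containing $Q$. We will show that the projections $P_Q$ make the trace small, using time-dependent weights of Agmon type \cite{Ag}.

Put $m_Q=M_Q^{1/d}$ and $\lambda_0=(d+1)^2$. Call $Q$ {\it heavy} if $\nu_Q\ge\sqrt n$. If there are heavy cubes, let $Q_*$ be one of them with the largest $M_Q$. Set
$$
\lambda_{Q_*}=\lambda_0\min\{m_{Q_*},n^{1/d}\},\qquad\lambda_Q=\lambda_0\quad(Q\ne Q_*).
$$
Let $r_Q(\tau)\in[0,\beta)$ equal $\tau_Q-\tau$ modulo $\beta$, and define
$$
D_Q(x,\tau)=1+|x-x_Q|^2+\lambda_0m_Qr_Q(\tau)/\beta,\qquad
w_Q=\ep m_Q\log_+(\lambda_Q/D_Q).
$$
Since $\lambda_Q\le\lambda_0\nu_Q^{2/d}$, the function $w_Q$ vanishes outside $O^{(4)}$. Since $\lambda_Q\le\lambda_0m_Q$, it vanishes just after time $\tau_Q$. Just before that time,
\begin{equation}\label{peak}
w_Q\ge{\ep\over2}\,m_Q\log\lambda_Q\quad\hbox{on }Q.
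\end{equation}

Let $w=\sum_{Q\in X}w_Q$ and $W(\tau)=\sum_iw(x_i,\tau)$. Multiply the evolving vector at time $\tau$ by $e^{W(\tau)}$. This operator is bounded at each particle number and $W(0)=W(\beta)$, so the trace is unchanged. The sources commute with $e^W$. The insertion $\partial_SV$ acquires the factor $\exp\{-\sum_{Q\in S}\sum_iw_Q(x_i,\tau_Q)\}$. By (\ref{peak}) and the presence of the $P_Q$, its norm becomes at most
\begin{equation}\label{gain}
\|\partial_SV\|\prod_{Q\in S}\exp\Big\{-{\ep\over4}M_Q^{1+1/d}\log\lambda_Q\Big\}.
\end{equation}
Between insertions, the new generator has real part
\begin{equation}\label{gen}
T-{\rm Re}\,V_{t,y}-\sum_i\big(|\nabla w|^2+\partial_\tau w\big)(x_i,\tau).
\end{equation}

Let $\Phi_{Q'}(\tau)$ be the essential supremum of $|\nabla w|^2+|\partial_\tau w|$ on a cube $Q'$. Only a bounded number of the $w_Q$ are nonzero on $Q'$, so
$$
\Phi_{Q'}^{1+d/2}\le C\ep^{1+d/2}\sum_{Q\in X}
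{m_Q^{d+2}\,1_{\{m_Qr_Q\le C\lambda_Q\}}\over(1+|Q-Q'|^2+m_Qr_Q)^{1+d/2}}.
$$
Using $\sum_{Q'}(1+|Q-Q'|^2+r)^{-1-d/2}\le C/(1+r)$, we obtain
\begin{equation}\label{cost}
\int_0^\beta\sum_{Q'}\Phi_{Q'}^{1+d/2}\,d\tau\le C\ep^{1+d/2}\sum_{Q\in X}M_Q^{1+1/d}\log\lambda_Q .
\end{equation}
Apply Young's inequality to each product $\Phi_{Q'}N_{Q'}$. By (\ref{pauli}) and (\ref{Vsmall}), for small $\ep$ the operator (\ref{gen}) is at least
$$
T/2-C|O|-C\sum_{Q'}\Phi_{Q'}^{1+d/2}.
$$

Choose $\mu_0$ with $|z|\le e^{\beta\mu_0}$ on ${\cal K}$. Moving $e^{\beta\mu_0N}$ into the generator costs a bounded factor per source, and leaves the contraction $(ze^{-\beta\mu_0})^N$. We now use (\ref{weyl}) with $H=T/2-\mu_0N$, for which $\Tr e^{-\beta H}\le e^{C|O|}\le C^n$. Fix $\ep$ so small that the loss coming from (\ref{cost}) is at most half the gain in (\ref{gain}). With (\ref{blocks}), the $M$-th term of (\ref{tele}) is then bounded by
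\begin{equation}\label{Mterm}
C^{n+k}\prod_{Q\in X}M_Q^{\gamma\nu_Q/2}\exp\big\{CM_Q-2cM_Q^{1+1/d}\log\lambda_Q\big\}.
\end{equation}

Half of the negative exponent absorbs $CM_Q$ and pays for the sum over $M$, leaving a factor $C^{|X|}\le C^{2n}$. We use the other half as follows. If $Q$ is not heavy, then
$$
M_Q^{\gamma\nu_Q/2}e^{-cM_Q^{1+1/d}}\le(C\nu_Q^\theta)^{\nu_Q/2}\le(Ca_n)^{\nu_Q/2}.
$$
For the heavy cubes, let $n'\le n$ be half the sum of their $\nu_Q$. Put $M_*=M_{Q_*}$ and $M_0=(n/\log(n+2))^{d/(d+1)}$. These cubes contribute at most
$$
M_*^{\gamma n'}\exp\{-cM_*^{1+1/d}\log\lambda_{Q_*}\}.
$$
If $M_*\le M_0$, this is at most $M_0^{\gamma n'}\le(Ca_n)^{n'}$. If $b=M_*/M_0>1$, then $\log\lambda_{Q_*}\ge c\log(n+2)$, and the contribution is at most
$$
(Ca_n)^{n'}\,b^{\gamma n}e^{-cnb^{1+1/d}}\le C^na_n^{n'}.
$$
Multiplying these bounds proves the lemma. \qed

\section{The upper bound}\label{sec-upper}

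The free propagator is diagonal in spin. For $0<\tau\le\beta$ it is given by
\begin{equation}\label{G}
G(x,\tau)=\int_{\R^d}{e^{ik\cdot x-\tau|k|^2}\over1+ze^{-\beta|k|^2}}\,{dk\over(2\pi)^d},
\qquad G(x,\tau-\beta)=-zG(x,\tau).
\end{equation}
We also view $G$ as a kernel $G(\zeta,\zeta')$ in the variables $\zeta=(\xi,\tau)$, $\tau\in[0,\beta]$. As an operator it is the inverse of $\partial_\tau-\Delta$ with the boundary condition $\psi(0)=-z\psi(\beta)$.

Consider the integral
\begin{equation}\label{wick}
{1\over2^nn!}\int\prod_{i=1}^nv(\xi_{2i-1},\xi_{2i})\,
\det\big[G(\zeta_a,\zeta_b)\big]_{a,b=1}^{2n}\,d\xi_1\cdots d\xi_{2n}\,d\tau_1\cdots d\tau_n,
\end{equation}
where $\zeta_a=(\xi_a,\tau_{\lceil a/2\rceil})$. On the torus, with $v$ and $G$ periodized, it equals $Z_{L,n}/Z_{L,0}$ by Wick's theorem.

For a profile with $|\nu|=2n$, let $\Xi(\nu)$ be (\ref{wick}) restricted to configurations with exactly $\nu_Q$ of the points $x_a$ in each $Q$. Put $\Xi(\nu)=0$ when $|\nu|$ is odd. For a lattice cube $\Lambda$, let
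$$
\Xi_\Lambda(g)=1+\sum_{\nu\ {\rm supported\ in}\ \Lambda}g^{|\nu|/2}\,\Xi(\nu).
$$
By Lemma \ref{lem-app},
\begin{equation}\label{pLambda}
p_n=\lim_{\Lambda\uparrow\R^d}(\beta|\Lambda|)^{-1}[g^n]\log\Xi_\Lambda(g).
\end{equation}

Let $O_1,\dots,O_r$ be the components of $O(\nu)$, and let $d_{ij}={\rm dist}(O_i,O_j)$. For a symmetric complex matrix $s$ with $s_{ii}=1$, a subscript $s$ on a kernel means that it is multiplied by $s_{ij}$ on $O_i\times O_j$. Let $\Xi(\nu;s)$ be $\Xi(\nu)$ with $v_s$ and $G_s$ in place of $v$ and $G$.

\begin{lemma}\label{lem-s}
There is a $c_0>0$ such that, if $|\nu|=2n$ and $|s_{ij}|\le2e^{c_0d_{ij}}$ for all $i,j$, then $|\Xi(\nu;s)|\le(Ca_n)^n$.
\end{lemma}

\proof
Let $G^O$ be the propagator with the Dirichlet Laplacian $\Delta_O$ in place of $\Delta$. Its operator norm is at most $C$.

By mollifying indicator functions, choose smooth cutoffs $\chi,\chi'$ whose derivatives are bounded independently of $\nu$, as follows. The function $\chi$ equals one on $O^{(2)}$ and is supported in $O^{(1)}$. The function $\chi'$ equals one on $O^{(4)}$ and is supported in $O^{(3)}$. Put $B=[-\Delta,\chi]$ and $B'=[-\Delta,\chi']$. Then
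$$
\chi G=G^O\chi+G^OBG,\qquad G\chi'=\chi'G^O-GB'G^O,\qquad B\chi'=0 .
$$
Hence $\chi G\chi'=G^O\chi'+G^OKG^O$, where $K=-BGB'$. Since $G^O$ does not connect different components, for points in the cubes of $X$ we have
\begin{equation}\label{resolv}
G_s=G^O+G^OK_sG^O .
\end{equation}

The coefficients of $B$ and $B'$ have supports at distance at least one. By the Appendix, $K$ therefore has a smooth kernel, and each of its derivatives is bounded by $Ce^{-c|x-x'|}$. So its restriction to a pair of cubes $Q,Q'$ has trace norm at most $Ce^{-c|Q-Q'|}$. For small $c_0$ it follows that $\|K_s\|_1\le C|O|$, and also that $|v_s|\le Ce^{-c|x-x'|}$. We may thus write
$$
K_s=\sum_j\kappa_j\,f_j\otimes f_j',\qquad\kappa_j\ge0,\qquad\sum_j\kappa_j\le Cn,
$$
with orthonormal systems $(f_j)$ and $(f_j')$ that vanish for $x\in O^{(4)}$.

The functions $G^Of_j$ and $f_j'G^O$ solve the forward and backward heat equations in $O^{(4)}$. By interior regularity, the expansion of the last term of (\ref{resolv}) converges uniformly on the cubes of $X$ to a continuous kernel. In particular (\ref{resolv}) holds also at equal times.

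Define matrices
$$
\begin{aligned}
\Gamma_{ab}&=G^O(\zeta_a,\zeta_b),& U_{aj}&=(G^Of_j)(\zeta_a),\\
U'_{ib}&=(f_i'G^O)(\zeta_b),& A_{ij}&=f_i'G^Of_j .
\end{aligned}
$$
By (\ref{resolv}) and multilinearity,
$$
\det[G_s(\zeta_a,\zeta_b)]=\sum_{J\ {\rm finite}}\Big(\prod_{j\in J}(-\kappa_j)\Big)
\det\begin{pmatrix}\Gamma&U_J\\U'_J&0\end{pmatrix}.
$$
Write the zero block as $A_{JJ}-A_{JJ}$ and expand in the second summand. This produces at most $4^{|J|}$ terms of the form
\begin{equation}\label{border}
\pm\det A_{J\setminus I',J\setminus I}\;
\det\begin{pmatrix}\Gamma&U_I\\U'_{I'}&A_{I'I}\end{pmatrix},
\qquad I,I'\subset J,\quad|I|=|I'| .
\end{equation}
The first determinant is at most $C^{|J|}$ in absolute value, since $\|A\|\le C$.

By Wick's theorem, the second determinant is, up to sign, a time-ordered expectation for the free gas in $O$. It contains the $n$ vertices together with $\int a^*(f_j(\tau))\,d\tau$ for $j\in I$ and the corresponding annihilation operators for $j\in I'$. Integrating over the vertices gives a time integral of coefficients $[t^\nu]R$, with $2|I|$ sources and $\tilde v=v_s$, divided by $\det(1+ze^{\beta\Delta_O})$.

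For $z\in{\cal K}$ and $0\le y\le1$ we have $|1+zy|\ge e^{-Cy}$. So the last determinant has modulus at least $e^{-C|O|}$. Also $\int\|f_j(\tau)\|_2\,d\tau\le\sqrt\beta$, and likewise for $f_j'$. Lemma \ref{lem-trace} now yields
$$
|\Xi(\nu;s)|\le(Ca_n)^n\prod_j(1+C\kappa_j)\le(Ca_n)^n .
$$
\qed

\noindent{\bf Proof of Theorem \ref{th-upper}:}
The polynomial $\Xi(\nu;s)$ factorizes when $s$ is block diagonal. The forest formula \cite{BK,AR} therefore expresses $\Xi(\nu)$ as a sum, over partitions of the set of components of $O(\nu)$, of products of the quantities
$$
\Xi^c(\nu')=\sum_{{\cal T}}\int\Big(\prod_{ij\in{\cal T}}\partial_{s_{ij}}\Big)\Xi(\nu';s)\,d\pi_{\cal T}(s).
$$
Here $\nu'$ is the part of $\nu$ belonging to one block, and ${\cal T}$ runs over the trees on the components of $O(\nu')$. Each $\pi_{\cal T}$ is a probability measure on matrices with entries in $[0,1]$. Consequently $\Xi_\Lambda(g)$ is the partition function of a polymer gas. The polymers are the profiles supported in $\Lambda$, with weights $g^{|\nu|/2}\Xi^c(\nu)$. Two of them are compatible when their sets $O(\nu)$ have no unit cube in common.

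By Lemma \ref{lem-s} and Cauchy's inequality with radii $e^{c_0d_{ij}}$,
$$
|\Xi^c(\nu)|\le(Ca_k)^k\sum_{{\cal T}}\prod_{ij\in{\cal T}}e^{-c_0d_{ij}},\qquad|\nu|=2k .
$$
Extend ${\cal T}$ to a tree on the unit cubes of $O(\nu)$. Use nearest neighbor edges inside each component, and a closest pair of cubes for each edge of ${\cal T}$. The product above is then at most $C^k$ times the product of $e^{-c_0|Q-Q'|}$ over the edges of the new tree.

The sum of the latter products, over trees with $j$ vertices containing a given cube $Q_0$, is at most $(4\sum_Qe^{-c_0|Q-Q_0|})^j$. Here $j\le Ck$. Given the new tree there are at most $C^k$ choices of $\nu$, and ${\cal T}$ is then determined. Thus
\begin{equation}\label{polysum}
\sum_{\nu:\ |\nu|=2k,\ x_{Q_0}\in O(\nu)}|\Xi^c(\nu)|\,e^{|O(\nu)|}\le(C_1a_k)^k .
\end{equation}

Fix $n$ and discard the polymers with $|\nu|>2n$. This does not affect $[g^n]\log\Xi_\Lambda$. If $|g|\le(2C_1a_n)^{-1}$, then (\ref{polysum}) and the monotonicity of $a_k$ give
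$$
\sum_{\nu:\ |\nu|\le2n,\ x_{Q_0}\in O(\nu)}|g|^{|\nu|/2}|\Xi^c(\nu)|\,e^{|O(\nu)|}\le1
$$
for every $Q_0$. This is the condition of Koteck\'y and Preiss \cite{KP}. It implies that the cluster expansion of the logarithm converges absolutely, and that the clusters covering a given cube contribute at most one. The logarithm of the truncated partition function is thus holomorphic and bounded by $|\Lambda|$ on this disc. By Cauchy's inequality,
$$
\big|[g^n]\log\Xi_\Lambda\big|\le|\Lambda|(2C_1a_n)^n,
$$
and (\ref{pLambda}) completes the proof. \qed

\section{The lower bound}\label{sec-lower}

Throughout this section we assume $d\ge3$ and (\ref{model}). By rescaling $g$ we may take $u(0)=1$. The periodized potential has an expansion
$$
u_L(x)=\sum_{q\in(2\pi/L)\Z^d}\alpha_qe^{iq\cdot x},\qquad\alpha_q\ge0,\qquad\sum_q\alpha_q=u_L(0).
$$
For $z>0$, $m\ge1$ and $0<\delta<\beta$, consider the Fredholm determinant on $L^2(\T_L)$
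$$
F(\lambda)=\det\big(1+ze^{(\beta-\delta)\Delta}e^{\delta(\Delta+\lambda m^2u_L)}\big)=\sum_{k\ge0}F_k\lambda^k .
$$
It describes one species of free fermions in a potential well which is switched on for a time $\delta$.

The next lemma bounds $F_k$ by the coefficients of the interacting gas. The positivity behind it is a form of Lieb's reflection positivity in spin space \cite{Li}. Cauchy--Schwarz lower bounds of this kind, for high moments of a pair interaction with nonnegative Fourier transform, appear in \cite{BCR} and \cite[Section 3]{CR}.

\begin{lemma}\label{lem-cs}
For every $k\ge0$,
$$
|F_k|^2\le{\big(\delta m^4u_L(0)\big)^k\over k!}\,Z_{L,k}(z).
$$
\end{lemma}

\proof
On the Fock space of one species, let $\rho_q=\sum_je^{iq\cdot x_j}$ and
$$
Y(q,\tau)=\Tr\big(z^Ne^{-(\beta-\tau_k)T}\rho_{q_k}\cdots\rho_{q_1}e^{-\tau_1T}\big).
$$
The full Fock space is the tensor product of two copies of this space, and $V=\sum_q\alpha_q\,\rho_q\otimes\rho_{-q}$. Since $T$ commutes with complex conjugation, $Y(-q,\tau)=\overline{Y(q,\tau)}$. Therefore
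\begin{equation}\label{square}
Z_{L,k}=\int_{0<\tau_1<\cdots<\tau_k<\beta}\ \sum_{q_1,\dots,q_k}\alpha_{q_1}\cdots\alpha_{q_k}|Y(q,\tau)|^2\,d\tau .
\end{equation}
Writing $F(\lambda)$ as a trace over Fock space and expanding, we also have
$$
F_k=m^{2k}\int_{0<\tau_1<\cdots<\tau_k<\delta}\ \sum_{q_1,\dots,q_k}\alpha_{q_1}\cdots\alpha_{q_k}Y(q,\tau)\,d\tau .
$$
The Cauchy--Schwarz inequality gives the result. \qed

We next show that a time of order $(\log m)/m$ suffices to make $F(1)$ very large.

\begin{lemma}\label{lem-one}
There are $A,c>0$ with the following property. If $m$ is a large integer, $m^2\le L\le e^m$, $z\ge e^{-m}$ and $\delta=A(\log m)/m$, then
$$
F(1)\ge\exp\{cm^{d+1}\log m\}.
$$
\end{lemma}

\proof
Identify $\T_L$ with $[-L/2,L/2)^d$, and put $H=-\Delta-m^2u_L$. Let $\eta\in(0,1/4)$ be a small number, depending only on $d$, to be fixed below.

We have $u_L\ge1-\eta/2$ on a fixed cube around the origin. By Dirichlet bracketing, $H$ has at least $J=\lfloor cm^d\rfloor$ eigenvalues below $-(1-\eta)m^2$. Let ${\cal E}$ be the span of the first $J$ eigenfunctions. We claim that
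\begin{equation}\label{overlap}
\langle\psi,e^{\beta\Delta}\psi\rangle\ge e^{-C_2m\log m},\qquad\psi\in{\cal E},\ \|\psi\|_2=1 .
\end{equation}

Choose $r_0$, independent of $m$, so that $u_L\le1/4$ for $|x|\ge r_0$. Let $\omega(x)=m(|x|-r_0)_+/2$. If $\phi$ is one of these normalized eigenfunctions and $e$ is its eigenvalue, integration by parts gives
$$
\int\big(-m^2u_L-e-|\nabla\omega|^2\big)e^{2\omega}|\phi|^2=-\int|\nabla(e^\omega\phi)|^2\le0 .
$$
The expression in parentheses is at least $m^2/4$ for $|x|>r_0$ and at least $-2m^2$ elsewhere. Hence $\|e^\omega\phi\|_2\le3$, and so $\|e^{m|x|/2}\psi\|_2\le e^{Cm}$.

It follows that $\widehat\psi(k)=\int_{[-L/2,L/2)^d}e^{-ik\cdot x}\psi(x)\,dx$ is bounded by $e^{Cm}$ for complex $k$ with $|k|\le m/4$. Let $P$ be its Taylor polynomial of total degree less than $j$, where $j$ is a constant multiple of $m$ chosen below. Then
\begin{equation}\label{taylor}
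|\widehat\psi(k)-P(k)|\le2e^{Cm}(4|k|/m)^j,\qquad|k|\le m/8 .
\end{equation}

The dual lattice $(2\pi/L)\Z^d$ contains a product grid ${\cal G}\subset[0,2]^d$ with $j$ equally spaced points per side and spacing at least $1/j$. Lagrange interpolation in each variable bounds $|P|$ on the unit polydisc by $(6e)^{dj}\max_{\cal G}|P|$. As $P$ has total degree less than $j$,
$$
|P(k)|\le\big((6e)^d\max\{1,|k|\}\big)^j\max_{\cal G}|P| .
$$
Put $k_1=\sqrt{8\eta}\,m$. Using (\ref{taylor}) on ${\cal G}$ and at $k$, we find for $|k|\le k_1$ that
$$
|\widehat\psi(k)|\le(C_dk_1)^j\max_{\cal G}|\widehat\psi|+4e^{Cm}(C_dk_1/m)^j,
$$
where $C_d\ge4$ depends only on $d$. Fix $\eta$ so that $C_dk_1\le m/2$. Then fix $j/m$ so large that the last term is at most $e^{-m}$.

On the other hand, $\|\nabla\psi\|_2^2\le m^2(u_L(0)-1+\eta)\le2\eta m^2$. Thus the frequencies $|k|\le k_1$ carry at least $3/4$ of the sum $L^{-d}\sum_k|\widehat\psi(k)|^2=1$, and $|\widehat\psi(k)|\ge cm^{-d/2}$ for one of them. We conclude that $\max_{\cal G}|\widehat\psi|\ge m^{-j-d}$. Keeping one term in
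$$
\langle\psi,e^{\beta\Delta}\psi\rangle=L^{-d}\sum_ke^{-\beta|k|^2}|\widehat\psi(k)|^2
$$
proves (\ref{overlap}).

Now $F(1)=\det(1+zS)$ with $S=e^{-\delta H/2}e^{(\beta-\delta)\Delta}e^{-\delta H/2}\ge0$. The space ${\cal E}$ is invariant under $H$, and $e^{(\beta-\delta)\Delta}\ge e^{\beta\Delta}$. So for unit vectors $\psi\in{\cal E}$,
$$
\langle\psi,S\psi\rangle\ge\exp\{\delta m^2/2-C_2m\log m\}.
$$
With $A=2(C_2+1)$, the operator $S$ has at least $J$ eigenvalues that are no smaller than $e^{m\log m}$. Hence $F(1)\ge(ze^{m\log m})^J$. \qed

To pass from the partition function to the pressure, we choose the fugacity so small that the volume factor in (\ref{pLn}) is harmless.

\begin{lemma}\label{lem-circle}
$\displaystyle\limsup_{n\to\infty}a_n^{-1}\max_{|z|=1/2}|p_n(z)|^{1/n}>0$.
\end{lemma}

\proof
Suppose not, and let $\ep\in(0,1)$. For a large integer $m$ set
$$
k_0=m^{d+3},\qquad L=k_0^2,\qquad z=L^{-d-1},\qquad n=\lceil m^{d+1}\log m\rceil,
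$$
and take $\delta$ from Lemma \ref{lem-one}.

By our supposition and Lemma \ref{lem-app}, there is a $C_\ep$ such that, for all large $m$,
$$
\max_{|z'|=1/2}|p_{L,k}(z')|\le C_\ep(\ep a_k)^k,\qquad0\le k\le k_0 .
$$
Since $p_{L,k}(0)=0$, Schwarz's lemma gives $|p_{L,k}(z)|\le2zC_\ep(\ep a_k)^k$. Expand the exponential in (\ref{pLn}). There are at most $(k+1)^j$ ways to write $k$ as an ordered sum of $j$ nonnegative integers, and $a_k$ is nondecreasing. Therefore, for $k\le k_0$ and large $m$,
$$
Z_{L,k}(z)\le(\ep a_k)^k\exp\{2\beta L^dzC_\ep(k+1)\}\le2(\ep a_k)^k .
$$

Now $a_n$ is of order $m^{d-2}$, so $\delta m^4u_L(0)\le Cn/a_n$. By Lemma \ref{lem-cs},
$$
|F_k|^2\le{2\over k!}\Big({C\ep na_k\over a_n}\Big)^k,\qquad k\le k_0,
$$
with $C$ independent of $\ep$. For $k\le n$ the right side is at most $2e^{C\ep n}$. For $k>n$ it is at most $2(eC\ep)^k$, because $a_k/k\le a_n/n$. Thus, if $\ep$ is small,
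\begin{equation}\label{low}
\sum_{k\le k_0}|F_k|\le Cne^{C\ep n}.
\end{equation}

For the remaining coefficients, (\ref{weyl}) gives
$$
|F(\lambda)|\le\det\big(1+ze^{\beta(\Delta+2m^2|u_L|)}\big),\qquad|\lambda|=2 .
$$
Impose Neumann conditions on the unit cubes, and let $u_Q=\sup_Q|u_L|$. A cube with $m^2u_Q\le1$ contributes at most $Cz$ to the logarithm of the determinant. Any other cube contributes at most $C(m^2u_Q)^{1+d/2}$. By (\ref{decay}) and $zL^d\le1$, the total is at most $Cm^{d+2}$. Cauchy's inequality gives
\begin{equation}\label{high}
\sum_{k>k_0}|F_k|\le2^{-k_0}e^{Cm^{d+2}}\le1 .
\end{equation}

Together, (\ref{low}) and (\ref{high}) show that $F(1)\le Cne^{C\ep n}$. But $F(1)\ge e^{cn}$ by Lemma \ref{lem-one}. Choosing $\ep$ small and then $m$ large gives a contradiction. \qed

The last step uses subharmonicity in a parameter, as was done for normal forms by P\'erez-Marco \cite{PM} and for resonances by Christiansen \cite{Ch}. It requires upper and lower bounds on the same scale, which we now have.

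\medskip
\noindent{\bf Proof of Theorem \ref{th-lower}:}
Each of the functions
$$
h_n(z)={1\over n}\log|p_n(z)|-\log a_n
$$
is subharmonic on the connected open set $\Omega$, or identically $-\infty$. By Theorem \ref{th-upper} they are locally uniformly bounded above. Let $h=\limsup h_n$, and let $h^*$ be its upper semicontinuous regularization.

By the Brelot--Cartan theorem, $h^*$ is subharmonic or identically $-\infty$, and $h=h^*$ outside a polar set; see \cite[Section 3.4]{Ra}. If $h^*\equiv-\infty$, Hartogs' lemma would give $h_n\to-\infty$ uniformly on compact sets. Lemma \ref{lem-circle} excludes this. Hence $\{h^*=-\infty\}$ is polar \cite[Section 3.5]{Ra}, and so is $\{h=-\infty\}$.

The map $\mu\mapsto e^{\beta\mu}$ is locally conformal. Thus $E=\{\mu\in\R:h(e^{\beta\mu})=-\infty\}$ is polar, that is, it has logarithmic capacity zero. Outside $E$ the first inequality in (\ref{main}) holds. The second is Theorem \ref{th-upper}. \qed

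\section{General potentials and fixed volume}\label{sec-further}

{\bf Proof of Corollary \ref{cor}:}
The coefficient $p_n$ is a homogeneous polynomial of degree $n$ in the potential. By Theorem \ref{th-lower}, $|p_n(v)|\ge(ca_n)^n$ along some subsequence. For such $n$,
$$
p_n(v'+\lambda v)=p_n(v)\,q_n(\lambda),
$$
where $q_n$ is monic of degree $n$. By P\'olya's inequality, the set $\{\lambda\in\R:|q_n(\lambda)|\le\ep^n\}$ has measure at most $4\ep$; see \cite[Chapter 5]{Ra}.

If the limit superior in (\ref{main}) vanishes for $v'+\lambda v$, then $\lambda$ lies in all but finitely many of these sets. By Fatou's lemma, such $\lambda$ form a set of measure at most $4\ep$. This holds for every $\ep>0$. The upper bound is again Theorem \ref{th-upper}. \qed

\noindent{\bf Proof of Theorem \ref{th-torus}:}
In this proof constants may depend on $L$. Put $\theta'=(d-2)/(d+2)$.

In (\ref{square}) keep only $q_1=\cdots=q_n=0$, noting that $\alpha_0=L^{-d}\int u>0$. Then $Y=\Tr z^NN^ne^{-\beta T}$. In this trace keep only a ground state with $M=\lceil n^{d/(d+2)}\rceil$ particles. We get
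$$
Z_{L,n}\ge{(\beta\alpha_0)^n\over n!}M^{2n}e^{-CM^{1+2/d}}\ge(cn^{\theta'})^n .
$$

Conversely, in the sector with $M$ particles, (\ref{pauli}) gives
$$
|V|\le C\sum_QN_Q^2\le CM^\gamma(T+C),\qquad T\ge cM^{1+2/d}-C .
$$
Apply (\ref{weyl}) and Cauchy's inequality on $|g|=cM^{-\gamma}$ in each sector. This yields
$$
Z_{L,n}\le\sum_{M\ge1}(CM^\gamma)^nC^Me^{-cM^{1+2/d}}\le(Cn^{\theta'})^n .
$$

The norms $\|\sum b_ng^n\|_r=\sum|b_n|r^n(n!)^{-\theta'}$ are submultiplicative. By the upper bound, $\|\sum_{n\ge1}Z_{L,n}g^n/Z_{L,0}\|_r<1$ for small $r$. Taking the logarithm, $\sum p_{L,n}g^n$ has finite norm for such $r$. If it had finite norm for all $r$, then so would its exponential, contrary to the lower bound on $Z_{L,n}$. These two statements are (\ref{torus}). \qed

\section{Appendix: The thermodynamic limit}

For $0<\tau\le\beta$, the function $G(x,\tau)$ is the heat kernel minus the inverse Fourier transform of
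$$
{ze^{-(\beta+\tau)|k|^2}\over1+ze^{-\beta|k|^2}} .
$$
Uniformly in $z\in{\cal K}$, this symbol extends holomorphically to a tube $|{\rm Im}\,k|\le c$, with Gaussian decay. Its transform and all derivatives of the transform therefore decay exponentially. In particular,
\begin{equation}\label{Gbound}
\int e^{c|x|}|G(x,\tau)|\,dx\le C,\qquad|G(x,\tau)|\le C\tau^{-d/2}e^{-c|x|}.
\end{equation}
The jump of $G$ at $\tau=0$ is supported at $x=0$, and $G$ solves the heat equation on either side of it. Hence $G$ is smooth for $|x|\ge1$ and $|\tau|<\beta$, with each derivative bounded by $Ce^{-c|x|}$.

\begin{lemma}\label{lem-app}
For $n\ge1$ the limit $p_n$ exists, is holomorphic on $\Omega$, and satisfies (\ref{pLambda}). Moreover,
$$
|p_{L,n}(z)-p_n(z)|\le(Cn)^{Cn}e^{-cL},\qquad z\in{\cal K}.
$$
\end{lemma}

\proof
Expand the determinant in (\ref{wick}). Each of the $(2n)!$ terms is a graph on $2n$ points. It has $n$ lines carrying $v$, and $2n$ lines carrying $G$ which form disjoint cycles. Taking the logarithm retains the connected graphs.

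Fix a connected graph and the times. Along each cycle the time differences, reduced to $(0,\beta]$, add up to a positive multiple of $\beta$. One of them is therefore at least $\beta/(2n)$. Delete one such line from each cycle, and complete the remaining paths to a spanning tree by adding $v$-lines. By (\ref{decay}) and (\ref{Gbound}), each tree line has bounded integral against $e^{c|x|}$. Every other line is bounded by $Cn^{d/2}e^{-c|x|}$.

With one point held fixed, the integral over $\R^d$ of the other points thus converges, locally uniformly in $z$. Configurations of diameter greater than $D$ contribute at most $(Cn)^{Cn}e^{-cD}$. Summing over graphs, integrating over the times and dividing by $\beta$ defines a holomorphic function $p_n$ that satisfies (\ref{pLambda}).

On the torus, unfold the periodization of the tree lines. What remains is a sum of integrals over Euclidean space, in which each line $e$ outside the tree is shifted by $j_eL$, $j_e\in\Z^d$. The term with all $j_e=0$ is the contribution of the graph to $p_n$. If some $j_e\ne0$, the displacements along the circuit formed by $e$ and the tree add up to $\pm j_eL$. The total length of the lines is then at least $L$. Half of the exponential decay gives a factor $e^{-cL}$, and the other half bounds the sums and integrals by $(Cn)^{Cn}$. \qed

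\end{document}
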